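\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,titlesec,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathfrak M}
\newcommand{\mc}{\mathcal}
\newcommand{\bn}{{\boldsymbol\nu}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hook}{hook}
\titleformat{\subsubsection}[runin]{\bfseries}{\thesubsubsection}{0.5em}{}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\title{Hilbert schemes of the projective plane\\ and toroidal Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
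\begin{document}
\maketitle

\begin{abstract}
The small quantum cohomology of the Hilbert scheme of $n$ points in $\PP^2$ is identified, for every $n$, with the Jacobian ring of $\tr(X+Y+q(XY)^{-1})$ on the space of pairs of invertible matrices with $\rk(XY-tYX)=1$. The Poincar\'e pairing becomes the residue pairing, and the two divisor classes become logarithmic derivatives of the potential. The potential is a sum of three generators of the toroidal Lie algebra of Hamiltonian vector fields on $\C^{*2}$. The proof uses a Fock space and a vertex operator factorization.
\end{abstract}

\tableofcontents

\section{Overview}

The subject of this paper is the quantum cohomology of the Hilbert scheme $\Hilb_n$ of $n$ points in $\PP^2$. We describe it in closed form for all $n$ by constructing a Landau--Ginzburg mirror.

The group $H^2(\Hilb_n)$ is spanned by the class $H$ of subschemes meeting a line and by $\delta=c_1(\mc O^{[n]})$. We weight a curve class $\beta$ by $q^{H\cdot\beta}(-t)^{\delta\cdot\beta}$. The structure constants of the small quantum product are polynomial in $q$ and rational in $t$ \cite{Ne}, so they define Frobenius algebras $QH_{q,t}(\Hilb_n)$.

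On the other side, if $t^k\ne1$ for $1\le k\le n$, consider the multiplicative Calogero--Moser space
\begin{equation}\label{eq:CM}
\M_t=\{(X,Y)\in\GL_n^2\mid \rk(XY-tYX)=1\}/\mathrm{PGL}_n .
\end{equation}
It is smooth of dimension $2n$. Put $Z=q(XY)^{-1}$ and
\[ W=\tr X+\tr Y+\tr Z. \]
On a dense chart with coordinates $x_i,y_i$ this reads
\[
W=\sum_{i=1}^n\Big(x_i+y_i+\frac q{x_iy_i}\prod_{j\ne i}g(x_i,x_j)\Big),
\qquad g(x,x')=\frac{(tx-x')(x-tx')}{t(x-x')^2}.
\]
Hessians are taken with respect to the volume form $\Omega=\prod_i d\log x_i\wedge d\log y_i$. On the critical locus, the derivative $t\partial_tW$ does not depend on a trivialization of the family $\M_t$.

\begin{thm}\label{thm:main}
Let $n\ge1$. For all $q\neq0$ and all but finitely many $t$, the critical points of $W$ on $\M_t$ are nondegenerate, and there is an isomorphism of algebras
\[ QH_{q,t}(\Hilb_n)\simeq\mc O(\Crit W),\qquad H\mapsto q\partial_qW=\tr Z,\qquad \delta\mapsto t\partial_tW .\]
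It takes integration over $\Hilb_n$ to the functional $f\mapsto\sum_{\Crit W}f/\Hess W$.
\end{thm}

In particular the quantum cohomology of $\Hilb_n$ is generically semisimple. This is predicted by Dubrovin's conjecture \cite{Du}, since $\Hilb_n$ has a full exceptional collection \cite{KS}. The theorem also gives the Vafa--Intriligator formula
\begin{equation}\label{eq:VI}
\int_{\Hilb_n}H^{\star a}\star\delta^{\star b}=\sum_{\Crit W}\frac{(\tr Z)^a(t\partial_tW)^b}{\Hess W}.
\end{equation}
We do not give closed formulas for the images of the higher Nakajima classes, and we do not treat other toric surfaces.

\subsection{Earlier work}

Graber computed the quantum cohomology of $\Hilb_2$ \cite{Gr}. For general $n$, the two-point invariants of curves contracted by the Hilbert--Chow morphism were found in \cite{LL}. The theory of $\PP^2\times\PP^1$, to which the general case is related, can be computed algorithmically \cite{MOOP}. Nesterov \cite{Ne} proved that the three-point invariants of $\Hilb_n$ agree with those of the orbifold $\mc S_n=[(\PP^2)^n/S_n]$, extending the case $n=2$ of Wise \cite{Wi}. An $I$-function for $\mc S_n$ is studied in \cite{Si}. Closed formulas for quantum multiplication by divisors are known for some other surfaces, such as $\C^2$ \cite{OP} and elliptic surfaces with $p_g>0$ \cite{OPi}. We know of no earlier presentation of $QH(\Hilb_n)$, or Landau--Ginzburg mirror for it, when $n\ge3$.

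The spaces \eqref{eq:CM} are studied in \cite{Ob,NS}. They are the phase spaces of the Ruijsenaars--Schneider system, which appears in a different role in quantum $K$-theory \cite{KZ}.

\subsection{Hamiltonian vector fields and Fock space}

We take the toroidal Lie algebra from the work of DeHority \cite{De}. He organizes the Hilbert schemes of $T^*E$, for an elliptic curve $E$, into a Fock module for the Lie superalgebra of Hamiltonian vector fields on $\C^{*2|2}$. The generators $w^{a,b}$ are permuted by $\GL(2,\Z)$. Their generating fields are built by multiplying simple fields by vertex operators in commuting modes. He also deforms the Hilbert schemes to Calogero--Moser spaces.

We consider Hamiltonians on the torus $\T=\C^{*2}$ itself. On $\T^{[n]}$ the functions $w^{a,b}=\tr X^aY^b$ satisfy the toroidal relations
\[\{w^{a,b},w^{c,d}\}=(ad-bc)\,w^{a+c,b+d},\]
and the fan of $\PP^2$ selects the Hamiltonian
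\[ W=w^{1,0}+w^{0,1}+q\,w^{-1,-1}. \]
Three parts of the proof resemble his picture, although no theorem of \cite{De} is used as an input.
\begin{itemize}
\item The functions on $\C^{*2|2}$ are the differential forms on $\T$. After twisting by $W$, the Fock space modelled on them is the orbifold cohomology of the $\mc S_n$ (Section~\ref{sec:fock}).
\item On the deformation $\M_t$, the Hamiltonians $w^{a,-1}$ factor through a vertex operator in the commuting modes $w^{k,0}$ (Lemma~\ref{lem:block}). This controls the limit $q\to0$.
\item The same factorization, together with the element of order three in $\GL(2,\Z)$, prevents critical points from escaping to infinity (Proposition~\ref{prop:compact}).
\end{itemize}

\subsection{Quantum differential equation}

We first prove an equivariant statement on the orbifold. Let $\C^{*3}$ act on $\PP^2$ so that $H$ restricts to $\lambda_1,\lambda_2,\lambda_3$ at the fixed points. From now on
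\[ W=\tr X+\tr Y+\tr Z+\lambda_1\log\det X+\lambda_2\log\det Y+\lambda_3\log\det Z .\]
On $\mc S_n$, let $H$ be the sum of the $n$ hyperplane classes, and let $\delta$ be $\sqrt{-1}$ times the class of the twisted sector of transpositions. Let $\star_u$ be the big quantum product at the point $u\delta$, with $u$ formal. The quantum connection is
\[ \nabla_q=q\partial_q+\hbar^{-1}H\star_u,\qquad \nabla_u=\partial_u+\hbar^{-1}\delta\star_u .\]
Write $a|_e$ for the eigenvalue of a class $a$ on an idempotent $e$.

\begin{thm}\label{thm:orb}
Put $t=e^u$, and assume that $q\ne0$ and that $\prod_i(h-\lambda_i)=q$ has distinct roots. The primitive idempotents $e$ of $\star_u$ correspond bijectively to the critical points of $W$ which have a limit at $t=1$, in such a way that
\[ H|_e=q\partial_qW,\qquad \delta|_e=t\partial_tW,\qquad (e,e)^{-1}=\Hess W .\]
The stationary phase expansion of $\int e^{W/\hbar}\Omega$ at each of these points is the value on the unit of a flat covector of $\nabla$.
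\end{thm}

The two sides are first matched at $u=0$. We then show that the first discrepancy in $u$ would be a divisor class, and that this class vanishes in the limit $q\to0$.

\section{Calogero--Moser spaces and toroidal Hamiltonians}

\subsection{The family}

\subsubsection{}
Let $\M=\M^n$ be the quotient by the free action of $\GL_n$ on the variety of tuples $(t,X,Y,v,w)$ satisfying
\begin{equation}\label{eq:adhm}
XY-tYX=vw,\qquad \C\langle X,Y\rangle v=\C^n .
\end{equation}
Here $t\in\C^*$, $X,Y\in\GL_n$, $v$ is a column vector and $w$ is a row vector.

The map $\M\to\C^*_t$ is smooth. Indeed, a matrix $\Phi$ orthogonal to the image of the differential of the equation satisfies $\Phi v=0$, $\Phi X=tX\Phi$ and $Y\Phi=t\Phi Y$. Its kernel is then a submodule containing $v$, so $\Phi=0$.

The fiber $\M_1$ is $\T^{[n]}$ \cite[Chapter 2]{Na}. If $t^k\ne1$ for $1\le k\le n$, then $v$ is automatically cyclic, as one sees by taking determinants on $\C^n/\C\langle X,Y\rangle v$. The fiber is then \eqref{eq:CM}. It is irreducible when $t$ is not a root of unity \cite{Ob}, so $\M$ is irreducible.

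\subsubsection{Coordinates}
Consider the dense open set where the eigenvalues of $X$ satisfy $x_i\ne x_j,tx_j$ for $i\ne j$. There we may take $X$ diagonal, $v=(1,\dots,1)^T$ and
\[Y_{ij}=\frac{(1-t)x_jy_j}{x_i-tx_j}\quad(i\neq j),\qquad Y_{ii}=y_i .\]
Cauchy's determinant formula gives
\begin{equation}\label{eq:cauchy}
\det Y=\prod_iy_i\prod_{i<j}g(x_i,x_j)^{-1},\qquad (Y^{-1})_{ii}=y_i^{-1}\prod_{j\ne i}g(x_i,x_j).
\end{equation}
We note that $g(x,x')=1-\kappa\,xx'/(x-x')^2$, where $\kappa=(t-1)^2/t$.

Divide $dX\,dY\,dv\,dw/(\det X\det Y)$ by the differentials of the equations and by the Haar form. This gives a nowhere vanishing relative volume form on $\M$. Diagonalizing $X$ contributes the Jacobian $\prod_{i\ne j}(x_i-x_j)$, and eliminating the $Y_{ij}$ contributes $\prod_{i\ne j}(x_i-tx_j)^{-1}$. By \eqref{eq:cauchy} the form is $\pm t^{-\binom n2}\Omega$. Thus $\Omega$ extends to a relative volume form on all of $\M$.

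\subsubsection{Vertex operator factorization}
A \emph{splitting} of a point of $\M$ is a decomposition of $\C^n$ into $X$-stable blocks, of dimensions $n_\sigma$, such that $x\ne x',tx'$ whenever $x,x'$ are eigenvalues of $X$ on different blocks. Let $X_\sigma,Y_\sigma,Z_\sigma,v_\sigma,w_\sigma$ be the diagonal blocks. Define
\[
\Gamma_\sigma(x)=\prod_{x'}g(x,x')=\exp\Big(\sum_{k>0}\frac{2-t^k-t^{-k}}k\,x^{-k}\sum_{\tau\ne\sigma}\tr X_\tau^k\Big).
\]
The product runs over the eigenvalues $x'$ on the other blocks, and the right side is its expansion at $x=\infty$.

\begin{lem}\label{lem:block}
Taking the blocks $(X_\sigma,Y_\sigma,v_\sigma,w_\sigma)$ identifies the space of split points with the open subset of the fiber product of the $\M^{n_\sigma}$ over $\C^*_t$ defined by the same condition on eigenvalues. Under this identification $\Omega=\prod\Omega_\sigma$, and for any polynomial $f$,
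\begin{align*}
\tr\big(f(X_\sigma)Z_\sigma\big)&=q\tr\big(f(X_\sigma)\Gamma_\sigma(X_\sigma)(X_\sigma Y_\sigma)^{-1}\big),\\
\det(X_\sigma Y_\sigma Z_\sigma)&=q^{n_\sigma}\det\Gamma_\sigma(X_\sigma),\\
\det Y&=\prod_\sigma\det Y_\sigma\cdot\prod g(x,x')^{-1}.
\end{align*}
The last product is over unordered pairs of eigenvalues on different blocks.
\end{lem}

\begin{proof}
The equation $X_\sigma Y_{\sigma\tau}-tY_{\sigma\tau}X_\tau=v_\sigma w_\tau$ determines the off-diagonal block $Y_{\sigma\tau}$ uniquely, and its image lies in $\C[X_\sigma]v_\sigma$. Hence $v$ is cyclic if and only if every $v_\sigma$ is cyclic for its own block. The formulas hold in the coordinates above, by \eqref{eq:cauchy} and Jacobi's formula for minors of $Y^{-1}$. They hold everywhere by density. The last one shows that $Y$ is invertible if and only if all $Y_\sigma$ are.
\end{proof}

\subsection{Critical points}

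\subsubsection{One point}
Let $h_1,h_2,h_3$ be the roots of $\prod_i(h-\lambda_i)=q$. Fix a simply connected open set $\mc U\subset\C^4_{q,\lambda}$ on which the roots are distinct. We take it to contain a point with $\lambda=0$, and to meet $\{q=0\}$ in a small ball on which $h_\sigma=\lambda_\sigma$. Identities proved on $\mc U$ extend by analytic continuation.

For $n=1$ the critical points $p_\sigma$ are given by $(X,Y,Z)=(h_\sigma-\lambda_1,h_\sigma-\lambda_2,h_\sigma-\lambda_3)$. Their Hessians are $\Delta_\sigma=\prod_{\tau\ne\sigma}(h_\sigma-h_\tau)$. Choose Morse coordinates in which $W=W(p_\sigma)+\xi\eta$. We label a monomial ideal in $\xi,\eta$ by the Jordan type of $\xi$ on the quotient ring. The symbol $\bn=(\nu^1,\nu^2,\nu^3)$ denotes a triple of partitions, of sizes $n_\sigma$ adding up to $n$.

\begin{lem}\label{lem:crit}
The critical points of $W$ on $\M_1$ are the subschemes which at each $p_\sigma$ are given by a monomial ideal $\nu^\sigma$. At such a point
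\[\Hess W=\prod_\sigma\Big(\Delta_\sigma^{n_\sigma}\prod_{\square\in\nu^\sigma}\hook(\square)^2\Big).\]
\end{lem}

\begin{proof}
On $\T^{[n]}$ the function $W$ is the sum of its values at the $n$ points, and the Hilbert scheme is locally a product over the support. Near a noncritical point of $\T$ we may take $W$ as a coordinate, and translation in this coordinate changes the sum. Near $p_\sigma$, the function $\sum\xi_i\eta_i$ is a moment map for the action $(s\xi,s^{-1}\eta)$. Its critical points are therefore the monomial ideals.

The Hessian is the determinant of the linearized Hamiltonian vector field. This field is induced by a field $f(\xi,\eta)(\xi\partial_\xi-\eta\partial_\eta)$ on $\T$, with $f(0)^2=-\Delta_\sigma$. Its linear part acts on the tangent space with eigenvalues $\pm f(0)\hook(\square)$. The higher terms have positive weight under scaling, so they do not change the eigenvalues.
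\end{proof}

Each of these points extends uniquely to a critical point for $t=e^u$ near $1$, also labelled by $\bn$. Let $I_\bn(\alpha)$ denote the stationary phase expansion of $\int e^{W/\hbar}\alpha$ there. We write
\begin{equation}\label{eq:F}
\frac{I_\bn(\Omega)(u)}{I_\bn(\Omega)(0)}=e^{\phi_\bn(u)/\hbar}\,U_\bn(u,\hbar).
\end{equation}
Here $\phi_\bn$ is the increment of the critical value, and $U_\bn$ is a power series with $U_\bn|_{\hbar=0}=(\Hess_\bn(0)/\Hess_\bn(u))^{1/2}$.

\begin{lem}\label{lem:limit}
The coefficients of $\phi_\bn$, $U_\bn$ and $\Hess_\bn$ extend holomorphically across $q=0$. At $q=0$,
\[\phi_{(\nu,\emptyset,\rho)}=\phi_{(\nu,\emptyset,\emptyset)}+\phi_{(\emptyset,\emptyset,\rho)},\qquad
\Hess_{(\nu,\emptyset,\rho)}=\Hess_{(\nu,\emptyset,\emptyset)}\Hess_{(\emptyset,\emptyset,\rho)} .\]
\end{lem}

\begin{proof}
For small $q$ and $u$, the eigenvalues of $X$ cluster near $0$, $\lambda_2-\lambda_1$ and $\lambda_3-\lambda_1$. Apply Lemma~\ref{lem:block} to these three blocks, and substitute
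\[(X_1,w_1)=q(X_1',w_1'),\qquad (Y_2,w_2)=q(Y_2',w_2').\]
This does not change $\Omega$. In the new variables, $W-(\sum n_\sigma\lambda_\sigma)\log q$ is holomorphic at $q=0$. At $q=u=0$ its critical point is nondegenerate, by the computation of Lemma~\ref{lem:crit}. This proves the first claim.

At $q=0$, every factor $g$ involving the first block equals $1$. If the second block is empty, the function is therefore a sum of functions of the other two blocks.
\end{proof}

\subsubsection{Compactness}

\begin{lem}\label{lem:bounded}
Consider a sequence of triples $(t,X,Y)$ with $t\to1$, $\rk(XY-tYX)\le1$, and bounded eigenvalues. Along a subsequence, the traces of all words in $X,Y$ converge to those of a pair of diagonal matrices. If the triples come from points of $\M$ and the eigenvalues stay away from zero, then a subsequence converges in $\M$.
\end{lem}

\begin{proof}
The rank condition has closed image in $\C^*_t\times(\mathrm{Mat}_n^2/\!/\GL_n)$, and this image is stable under scaling. Two matrices whose commutator has rank at most one are simultaneously triangularizable \cite{Gu}. So the fiber of the image over $t=1$ consists of diagonal pairs. If the traces were unbounded, rescaling would give a nonzero limit in this fiber with both matrices nilpotent, which is impossible.

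For the last claim, drop the invertibility of $X,Y$ in \eqref{eq:adhm}. The resulting GIT quotient is projective over the affine quotient. The invariants $w\,a(X,Y)\,v=\tr(a(X,Y)(XY-tYX))$ are traces, so they are bounded as well. The limit has $X$ and $Y$ invertible.
\end{proof}

\begin{prop}\label{prop:compact}
Let $\lambda=0$ and $q=1$. For $t$ near $1$, the points $\bn$ are the only critical points of $W$ on $\M_t$.
\end{prop}

\begin{proof}
Take a sequence of critical points with $t\to1$ and $t\ne1$. It suffices to show that the eigenvalues of $X,Y,Z$ are bounded. Indeed, $\det XYZ=1$ then keeps them away from zero, and Lemmas~\ref{lem:bounded} and~\ref{lem:crit} apply.

The identity $YZ-tZY=Z(XY-tYX)X^{-1}$ shows that cyclic permutation of $(X,Y,Z)$ is an automorphism of $\M_t$ preserving $W$. Suppose the eigenvalues are unbounded, and divide the three matrices by the largest modulus of an eigenvalue. We obtain critical points for parameters $q\to0$. By Lemma~\ref{lem:bounded}, we may assume that $(X,Y)$ and $(X,Z)$ converge to diagonal pairs with entries $(x_i,y_i)$ and $(x_i,z_i)$. All entries have modulus at most $1$. By the cyclic symmetry, we may assume that some $x_i$ equals a number $a$ of modulus $1$.

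Split $X$ into two blocks, the first consisting of the $m$ eigenvalues that tend to $a$. The projector onto this block is a polynomial in $X$ with convergent coefficients. By Lemma~\ref{lem:block}, we may scale $(Y_1,w_1)$ or $(X_1,w_1)$ separately. The derivatives of $W$ in these two directions vanish, which gives
\[ \tr Y_1=\tr Z_1,\qquad \tr X_1=\tr Z_1+\tr(b(X)Z). \]
Here $b$ comes from the logarithmic derivatives of the $\Gamma_\sigma$. It tends to zero near the limiting spectrum of $X$, because $\kappa\to0$ and the two blocks stay apart. In the limit,
\[ ma=\sum_{x_i=a}y_i=\sum_{x_i=a}z_i .\]
Since $|y_i|,|z_i|\le|a|$, all these $y_i$ and $z_i$ equal $a$. Hence $\det(X_1Y_1Z_1)\to a^{3m}\ne0$. But Lemma~\ref{lem:block} says that this determinant is $q^m\det\Gamma_1(X_1)$, which tends to zero.
\end{proof}

\section{Fock space and twisted cohomology}\label{sec:fock}

Let $\Lambda=\C[q^{\pm1},\lambda,\hbar^{\pm1}]$. The form $dW$ is algebraic, so we may define
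\[ G_n=\mathbb H^{2n}\big(\T^{[n]},\ \Omega^\bullet\otimes\Lambda,\ d+dW/\hbar\big). \]
The functionals $I_\bn$ at $u=0$ are defined on $G_n$. Let $\mc H_n$ be the equivariant Chen--Ruan cohomology of $\mc S_n$, tensored with $\C[q]$.

We grade by complex degree, with $\deg\lambda_i=\deg\hbar=1$, $\deg q=3$ and $\deg u=0$. On the mirror, the grading is given by scaling $X$ and $Y$ with weight one. This preserves $dW/\hbar$ and $\Omega$.

\subsubsection{One point}
We use Givental's mirror theorem for $\PP^2$ \cite{Gi1}. For $n=1$, the twisted complex has cohomology only in degree $2$. The module $G_1$ is free on $\Omega$, $\hbar\nabla_q\Omega$ and $(\hbar\nabla_q)^2\Omega$, where $\nabla_q$ is the Gauss--Manin connection, and $\prod_i(\hbar\nabla_q-\lambda_i)\Omega=q\Omega$. Sending $1,H,H^2$ to this basis identifies $\mc H_1\otimes\Lambda$, with its quantum connection, with $G_1$. Twisting by $kW$ in place of $W$ has the effect of replacing $\hbar$ by $\hbar/k$.

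Orient the integral $I_\sigma$ at $p_\sigma$ so that its cycle meets the curve $\{\xi=0\}$ with intersection number $1$. Fix $c=\pm2\pi$; its sign is chosen in \ref{sssec:two}. Then
\[ I_\sigma(\gamma)=c\hbar\,e^{W(p_\sigma)/\hbar}\rho_\sigma(\gamma;\hbar),\qquad \rho_\sigma(\gamma;\hbar)=\Delta_\sigma^{-1/2}\,\gamma|_\sigma+O(\hbar), \]
and this formula defines the square root of $\Delta_\sigma$. The coefficients of $\rho_\sigma$ are holomorphic on $\mc U$, by the substitution in Lemma~\ref{lem:limit}.

\subsubsection{Nakajima correspondences}
Let $\mu$ be a partition of $n$ of length $\ell$. Let $N_\mu\subset\T^\ell\times\T^{[n]}$ be the closure of the locus where the $\ell$ points are distinct and the subscheme has length $\mu_j$ at the $j$th one. It has dimension $n+\ell$.

By \cite{dCM}, these correspondences identify the direct image of the constant sheaf under the Hilbert--Chow morphism with the sum over $\mu$ of the $\operatorname{Aut}(\mu)$-invariant direct images from $\T^\ell$, suitably shifted. The inverse is given by the transposed correspondences, up to nonzero constants. By the Riemann--Hilbert correspondence, the same holds for $\mc D$-modules. The form $dW$ comes from the symmetric product, and it pulls back to $\sum\mu_j\,dW_j$ on $\T^\ell$. So the decomposition passes to twisted cohomology.

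The module $\mc H_n$ has the same decomposition. It is spanned by the classes $\mathfrak p_\mu(\gamma_1,\dots,\gamma_\ell)$, defined as the $S_n$-average of $\gamma_1\boxtimes\dots\boxtimes\gamma_\ell$ on the fixed locus of a permutation of cycle type $\mu$. This sector has age $n-\ell$. We obtain an isomorphism of graded modules
\[
\Theta:\mc H_n\otimes\Lambda\to G_n,\qquad
\mathfrak p_\mu(\gamma)\mapsto\frac{(c\hbar)^{n-\ell}\prod_j\mu_j}{n!}\,N_{\mu*}(\gamma_1\boxtimes\dots\boxtimes\gamma_\ell),
\]
where $\gamma_j$ is viewed as a class twisted by $\mu_jW$.

We have $\Theta(1)=[\Omega]$. Indeed, $\Omega$ pulls back to zero on a resolution of $N_\mu$ when $\ell<n$, for reasons of dimension. For $\ell=n$ it pulls back to the product form on $\T^n$.

\subsubsection{Schur functions}
Let $\chi^\nu$ be the irreducible characters of the symmetric groups. Define covectors on $\mc H_n$ by
\begin{equation}\label{eq:rho}
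\rho_\bn(\mathfrak p_\mu(\gamma))=\sum_s\prod_\sigma\chi^{\nu^\sigma}\big((\mu_j)_{s(j)=\sigma}\big)\prod_j\rho_{s(j)}(\gamma_j;\hbar/\mu_j).
\end{equation}
The sum is over maps $s:\{1,\dots,\ell\}\to\{1,2,3\}$ with $\sum_{s(j)=\sigma}\mu_j=n_\sigma$. These covectors are homogeneous of degree $-n$. They form a basis modulo $\hbar$ at every point of $\mc U$, because character tables are invertible. Put $w_\bn=\sum n_\sigma W(p_\sigma)$.

\begin{prop}\label{prop:schur}
At $u=0$, the functional $I_\bn\circ\Theta$ is a nonzero multiple of $e^{w_\bn/\hbar}\rho_\bn$.
\end{prop}

\begin{proof}
We adapt the triangularity argument of Nakajima and Vasserot \cite{Na,Va}. Near the cycle $\sum n_\sigma p_\sigma$, the Hilbert scheme is a product, and $N_\mu$ is a union of products indexed by the maps $s$. So it suffices to treat $(\C^2)^{[n]}$ with the function $f=\sum\xi_i\eta_i$.

Let $K$ be its twisted cohomology with coefficients in formal Laurent series in $\hbar$. It is a sum of lines $K_\nu$, one for each critical point, and $I_\nu$ detects the component in $K_\nu$. If $f$ vanishes on a closed subvariety $L$, then $f$ acts locally nilpotently on local cohomology along $L$. Multiplication by $e^{-f/\hbar}$ therefore maps cohomology with supports in $L$ to twisted cohomology, compatibly with the correspondences. In particular, an $n$-dimensional $L$ has a class $[L]\in K$, whose components at critical points outside $L$ vanish.

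For $n=1$, a class $\gamma$ equals $I(\gamma)[\xi=0]$. Also $[\eta=0]=-[\xi=0]$, since the cycle $\eta=-\bar\xi$ meets the two axes with opposite signs. For general $n$, the classes $p_\mu=N_{\mu*}[\xi=0]^{\boxtimes\ell}$ form a basis of $K$. We use them as power sums to identify $K$ with symmetric functions of degree $n$.

Let $L^\nu$ be the closure of the locus of subschemes having lengths $\nu_j$ at distinct points of $\{\xi=0\}$. By \cite[Section 9.3]{Na}, $[L^\nu]$ is the monomial symmetric function $m_\nu$. The generic Jordan type of $\xi$ on $L^\nu$ is $\nu$. So $L^\nu$ contains the critical point $\rho$ only if $\rho\le\nu$ in the dominance order. Counting dimensions,
\[ \bigoplus_{\rho\le\nu}K_\rho=\langle m_\rho\mid\rho\le\nu\rangle=\langle s_\rho\mid\rho\le\nu\rangle .\]
Exchanging $\xi$ and $\eta$ replaces every $p_k$ by $-p_k$ and transposes the labels of the critical points. It thus gives the same equality of the outer terms for $\rho\ge\nu$. Hence $K_\nu$ is spanned by the Schur function $s_\nu$.

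Since $p_\mu=\sum_\nu\chi^\nu(\mu)s_\nu$, the value $I_\nu(p_\mu)$ is $\chi^\nu(\mu)$ times a nonzero factor independent of $\mu$. The normalization of $\Theta$ turns the remaining product $\prod_j(c\hbar/\mu_j)$ into a factor independent of $\mu$. This gives \eqref{eq:rho}.
\end{proof}

\section{Quantum cohomology of the symmetric product}

\subsubsection{Degree zero}\label{sssec:zero}
At $q=0$, localization writes the theory of $\mc S_n$ as the sum, over triples $(n_\sigma)$, of the theories of $\prod_\sigma[\C^{2n_\sigma}/S_{n_\sigma}]$. By the product formula \cite{AJT}, the algebra $\star_u$ on each summand is the tensor product of the algebras of the three factors. So the eigenvalues of $\delta$ are additive over $\sigma$, and the norms of the idempotents are multiplicative.

At $u=0$, each factor is the center of the group algebra, by the map $1_g\mapsto\Delta_\sigma^{\operatorname{age}(g)/2}g$ \cite{FG}. Comparing with \eqref{eq:rho}, we see that the covectors $\rho_\bn|_{q=\hbar=0}$ are multiples of the characters of this algebra. We label the idempotents $e_\bn$ accordingly. At $q=u=0$,
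\begin{equation}\label{eq:classical}
H|_\bn=\sum_\sigma n_\sigma\lambda_\sigma,\qquad
\delta|_\bn=\sqrt{-1}\sum_\sigma\Delta_\sigma^{1/2}\operatorname{cont}(\nu^\sigma),\qquad
(e_\bn,e_\bn)^{-1}=\Hess_\bn,
\end{equation}
where $\operatorname{cont}$ is the sum of the contents of the boxes. The last equality follows from Lemma~\ref{lem:crit} and the hook length formula.

\subsubsection{The connection at $u=0$}
The next lemma is an elementary case of the relation between symmetric products and covers used by Costello \cite{Co}.

\begin{lem}\label{lem:H}
We have $H\star_0\mathfrak p_\mu(\gamma_1,\dots,\gamma_\ell)=\sum_j\mu_j\,\mathfrak p_\mu(\gamma_1,\dots,H\star\gamma_j,\dots,\gamma_\ell)$. In particular the covectors $e^{w_\bn/\hbar}\rho_\bn$ are flat for $\nabla_q$.
\end{lem}

\begin{proof}
A twisted stable map to $\mc S_n$ is a degree $n$ cover of the source together with a map from the cover to $\PP^2$. In genus zero, with monodromies $(1,g,g^{-1})$, the cover is a union of curves of arithmetic genus zero, one for each cycle of $g$. Since $\PP^2$ is convex, the moduli stack is unobstructed, and maps with smooth source are dense. The pushforward of its fundamental class under evaluation can therefore be computed on this open locus.

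In every degree, including zero, this locus is the quotient of $\prod_j\operatorname{Map}(\PP^1,\PP^2)$ by the centralizer of $g$. The $j$th line covers the source by $z\mapsto z^{\mu_j}$. The insertion $H$ is a sum of $n$ terms, one for each preimage of the untwisted marking, and $\mu_j$ of these lie on the $j$th line. Each such term gives quantum multiplication by $H$ on the $j$th factor, and by $1$ on the others.
\end{proof}

\subsubsection{Formal splitting}\label{sssec:split}
We use the following form of Givental's asymptotic fundamental solution \cite[Section 1]{Gi2}. Where $\star_0$ is semisimple, the big quantum connection splits uniquely into connections of rank one, over power series in $\hbar$ and in the big parameters. This splitting lifts the decomposition by idempotents. Its projectors are obtained recursively by algebraic operations and differentiation. They are therefore holomorphic in $(q,\lambda)$ and homogeneous of degree zero.

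A flat covector on the summand of an idempotent $e$ has the form $e^{\psi/\hbar}R$. Here $d\psi$ is the eigenvalue one-form, and $R$ is a power series in $\hbar$ whose leading term is a constant multiple of $a\mapsto(e,e)^{1/2}a|_e$.

\begin{prop}\label{prop:split}
The product $\star_0$ is semisimple on $\mc U$. At $u=0$ its formal splitting is the one given by the basis $\rho_\bn$. Moreover $H|_\bn=\sum n_\sigma h_\sigma$ and $(e_\bn,e_\bn)^{-1}=\Hess_\bn$ at $u=0$.
\end{prop}

\begin{proof}
The product is semisimple near $q=0$. Write a projector $P$ of the splitting as a matrix $P_{\bn\bn'}$ in the basis \eqref{eq:rho}. By Lemma~\ref{lem:H}, flatness reads
\[ \hbar\,q\partial_qP_{\bn\bn'}=\pm\sum_\sigma(n_\sigma-n'_\sigma)h_\sigma\cdot P_{\bn\bn'} .\]
As $P$ is a power series in $\hbar$, the entries with $(n_\sigma)\ne(n_\sigma')$ vanish. The remaining entries are independent of $q$.

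At $q=\hbar=0$, the matrix $P$ is a coordinate projector by \ref{sssec:zero}. So the same is true at $\hbar=0$ for small $q$. The coordinate projectors are thus multiplications by idempotents near $q=0$, and by continuation on all of $\mc U$. It follows that $\star_0$ is semisimple on $\mc U$, and that $P$ is defined there.

The coefficient of $\hbar^k$ in $P_{\bn\bn'}$ is homogeneous of degree $-k$ and independent of $q$. Near a point of $\mc U$ with $\lambda=0$, it is a holomorphic function of $\lambda$ alone. Hence it vanishes for $k>0$, and $P$ is a coordinate projector.

The value of $H|_\bn$ is read off from $w_\bn$. Finally, $(e_\bn,e_\bn)^{1/2}$ is a $q$-independent multiple of $\rho_\bn(1)|_{\hbar=0}$, and hence of $\prod\Delta_\sigma^{-n_\sigma/2}$. The constant is fixed by \eqref{eq:classical}.
\end{proof}

Let $S(u)$ be the solution of $\partial_uS=\hbar^{-1}S\circ(\delta\star_u)$ with $S(0)=1$. Its coefficients lie in $\operatorname{End}(\mc H_n)[\hbar^{-1}]$, and it is homogeneous of degree zero. It transports flat covectors from $0$ to $u$. By Proposition~\ref{prop:split},
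\begin{equation}\label{eq:R}
\rho_\bn\circ S(u)=e^{\psi_\bn(u)/\hbar}R_\bn(u),\qquad \psi_\bn(u)=\int_0^u\delta|_\bn\,du .
\end{equation}
The $R_\bn$ are power series in $u$ and $\hbar$, holomorphic on $\mc U$, with $R_\bn(0)=\rho_\bn$.

\section{Determination by the large radius limit}

\subsubsection{Two points in one chart}\label{sssec:two}
Let $n=2$, $q=0$ and $\bn=(\emptyset,\emptyset,\nu)$, and put $t_i=\lambda_3-\lambda_i$. By the computation of the quantum cohomology of $[\C^4/S_2]$ in \cite{BG,OP}, the two eigenvalues $\partial_u\psi_\bn$ are the roots of
\begin{equation}\label{eq:quad}
E^2-(t_1+t_2)\frac{t-1}{t+1}E+t_1t_2=0 .
\end{equation}

On the mirror, put $s=(x_1-x_2)^2/x_1x_2$. The potential is
\[ x_1+x_2+y_1+y_2-t_1\log x_1x_2-t_2\log y_1y_2+t_2\log(1-\kappa/s). \]
Solving the critical equations for $y_1,y_2$ and for the common scale of $x_1,x_2$ leaves
\[t_1\log(s+4)+t_2\log(1-\kappa/s),\]
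up to a constant. Its critical points satisfy $t_1s(s-\kappa)+t_2\kappa(s+4)=0$. For both solutions, $s$ and $\kappa/s$ tend to zero as $t\to1$, so the eigenvalues of $X$ and $Y$ tend to $t_1$ and $t_2$. By Lemma~\ref{lem:bounded}, these solutions are the two critical points $\bn$.

At these points $\partial_u\phi_\bn=-t_2(t-t^{-1})/(s-\kappa)$. Using $(t-t^{-1})^2=\kappa(\kappa+4)$, the critical equation becomes \eqref{eq:quad}.

The roots of \eqref{eq:quad} at $t=1$ are distinct and opposite. Changing the sign of $c$ changes the signs of the $\Delta_\sigma^{1/2}$, and so interchanges the two values $\delta|_\bn$ in \eqref{eq:classical}. We fix the sign of $c$ so that $\phi_\bn=\psi_\bn$ at $q=0$ for these two triples.

\subsubsection{Comparison}
The relative twisted de Rham cohomology of $\M\to\C^*_t$ carries a Gauss--Manin connection $\nabla^{\rm GM}_u$. Define
\[ f(u)=\sum_{m\ge0}\frac{u^m}{m!}\,\Theta^{-1}\Big((\nabla^{\rm GM}_u)^m[\Omega]\big|_{u=0}\Big),\qquad k(u)=S(u)^{-1}f(u). \]
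Both series have coefficients in $\mc H_n\otimes\Lambda$. They are homogeneous of degree zero, and $f(0)=k(0)=1$.

Stationary phase expansions are horizontal for the Gauss--Manin connection. Hence $I_\bn(\Theta f(u))$ is the Taylor series of $I_\bn(\Omega)$ in $u$. Combining Proposition~\ref{prop:schur} with \eqref{eq:F} and \eqref{eq:R}, we get
\begin{equation}\label{eq:compare}
R_\bn(u)\big(k(u)\big)=\rho_\bn(1)\,U_\bn\;e^{(\phi_\bn-\psi_\bn)/\hbar}.
\end{equation}

\begin{prop}\label{prop:compare}
For all $\bn$ we have $\phi_\bn=\psi_\bn$ and $\Hess_\bn=(e_\bn,e_\bn)^{-1}$. Moreover $k(u)=1$.
\end{prop}

\begin{proof}
We use induction on $n$. For $n=1$, nothing depends on $u$. Let $n\ge2$.

The matrix of the $R_\bn$ is holomorphic and invertible at $q=0$. The right side of \eqref{eq:compare} is holomorphic there by Lemma~\ref{lem:limit}. So the coefficients of $k$, which are Laurent polynomials in $q$, are polynomials in $q$.

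Suppose that $\phi_\bn-\psi_\bn=\varepsilon_\bn u^m+O(u^{m+1})$ for all $\bn$, where $m\ge1$. By \eqref{eq:compare}, the coefficient of $u^m$ in $k$ has at most a simple pole at $\hbar=0$. Its residue $\varepsilon\in\mc H_n$ has eigenvalues $\varepsilon|_\bn=\varepsilon_\bn$ at $u=0$. The class $\varepsilon$ has degree one, while $q$ has degree three. Therefore
\[ \varepsilon=a\,\delta+b\,H+l(\lambda), \]
with constants $a,b$ and a linear form $l$.

Now set $q=0$. If $\nu$ and $\rho$ are both nonempty, then $\varepsilon_{(\nu,\emptyset,\rho)}=0$. This follows from the induction hypothesis, Lemma~\ref{lem:limit} and \ref{sssec:zero}. We evaluate $\varepsilon$ on such triples using \eqref{eq:classical}.
\begin{itemize}
\item If $n\ge3$, comparing $\nu=(2)$ with $\nu=(1,1)$ gives $a=0$. Comparing $|\nu|=1$ with $|\nu|=2$ then gives $b=0$.
\item If $n=2$, the two triples of \ref{sssec:two} give $a=0$. Comparing either of them with $((1),\emptyset,(1))$ gives $b=0$.
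\end{itemize}
In both cases $l=0$ as well. So $\varepsilon=0$, and $\phi_\bn=\psi_\bn$ to all orders.

By \eqref{eq:compare}, the series $k$ now has no pole in $\hbar$. Its coefficients are polynomial in $q,\lambda,\hbar$ and have degree zero, so $k(u)\in\C[[u]]$. Setting $\hbar=0$ in \eqref{eq:compare}, and using \ref{sssec:split} and Proposition~\ref{prop:split}, we find
\[ k(u)^2=(e_\bn,e_\bn)^{-1}/\Hess_\bn .\]
Take $q=0$ and $\bn=(\nu,\emptyset,\rho)$ with $\nu,\rho$ nonempty. The right side is multiplicative in the two partitions, so it equals $1$ by induction. Since $k(0)=1$, we conclude that $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orb}]
Proposition~\ref{prop:compare} gives the formulas for $\delta|_\bn$ and $(e_\bn,e_\bn)$. The functions $H|_\bn$ and $q\partial_qW$ agree at $u=0$ by Proposition~\ref{prop:split}. Their derivatives in $u$ are $q\partial_q(\delta|_\bn)$ and $q\partial_q\partial_u\phi_\bn$, which also agree. Finally, $k=1$ says that $I_\bn(\Omega)$ is the value on the unit of the flat covector $I_\bn\circ\Theta\circ S(u)$.
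\end{proof}

\subsubsection{Passage to the Hilbert scheme}
We use the crepant resolution theorem for toric del Pezzo surfaces in the following form.

\begin{thm}[Nesterov \cite{Ne}]\label{thm:nesterov}
There is a linear isomorphism $H^*(\Hilb_n)\simeq H^*_{\rm CR}(\mc S_n)$ which preserves the pairing and the classes $1$, $H$, $\delta$, and has the following property. The coefficient of each power of $q$ in a three-point genus zero series of $\Hilb_n$ is a rational function of $t$, regular at $t=1$. Its expansion in $u=\log t$ is the corresponding three-point function of $\mc S_n$ at $u\delta$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\lambda=0$. By homogeneity we may take $q=1$. By Proposition~\ref{prop:compact}, for $t$ near $1$ the critical scheme of $W$ on $\M_t$ consists of the reduced points $\bn$. The critical scheme in $\M$ is therefore finite and \'etale over the complement of a finite set of values of $t$. By Theorem~\ref{thm:nesterov} and Proposition~\ref{prop:split}, the algebra $QH_{1,t}(\Hilb_n)$ is semisimple at $t=1$, and hence outside a finite set.

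The class $\mathsf e=\sum_e(e,e)^{-1}e$ is the quantum product of the K\"unneth components of the diagonal, so it is rational in $t$. Consider the characteristic polynomials of
\[ a_1H+a_2\delta+a_3\mathsf e\quad\text{on }QH_{1,t},\qquad a_1\tr Z+a_2\,t\partial_tW+a_3\Hess W\quad\text{on }\mc O(\Crit W), \]
where the $a_i$ are indeterminates. Both are rational in $t$. Their expansions at $t=1$ agree by Theorems~\ref{thm:orb} and~\ref{thm:nesterov}, so they are equal. For all but finitely many $t$, there is thus a bijection between idempotents and critical points which matches all three quantities. This bijection gives the required isomorphism.
\end{proof}

\subsubsection{The case $n=2$}
Here the critical equations can be solved by hand. The nine critical points are given by a cube root of $q$ and a root $m$ of
\[ m^3-3m^2+t^{-1}(t+1)^2=0, \]
with
\[ H=q^{1/3}m,\qquad \delta=q^{1/3}\frac{t^{-1}-t}{m(m-2)},\qquad \Hess W=9q^{4/3}m^2 .\]
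Formula \eqref{eq:VI} gives
\[
\int H^{\star4}=3,\qquad \int H^{\star2}\star\delta^{\star2}=-2,\qquad \int H\star\delta^{\star3}=3\,\frac{1-t}{1+t},\qquad \int H^{\star7}=q(51-15t-15t^{-1}).
\]
At $t=0$, the first three are the classical intersection numbers on $\Hilb_2$. In the fourth, the coefficient $15=3+9+3$ of $q(-t)^{-1}$ is the sum of the two-point invariants $\langle H^i,H^{6-i}\rangle$ for lines in the fibers of $\Hilb_2\to\check\PP^2$.

\begin{thebibliography}{99}
\bibitem{AJT} E. Andreini, Y. Jiang, H.-H. Tseng, \emph{Gromov--Witten theory of product stacks}, Comm. Anal. Geom. 24 (2016).
\bibitem{BG} J. Bryan, T. Graber, \emph{The crepant resolution conjecture}, Proc. Sympos. Pure Math. 80 (2009).
\bibitem{dCM} M. de Cataldo, L. Migliorini, \emph{The Douady space of a complex surface}, Adv. Math. 151 (2000); \emph{The Chow groups and the motive of the Hilbert scheme of points on a surface}, J. Algebra 251 (2002).
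\bibitem{Co} K. Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006).
\bibitem{De} S. DeHority, \emph{Elliptic surfaces and toroidal superalgebras}, arXiv preprint (2023).
\bibitem{Du} B. Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proc. ICM Berlin (1998).
\bibitem{FG} B. Fantechi, L. G\"ottsche, \emph{Orbifold cohomology for global quotients}, Duke Math. J. 117 (2003).
\bibitem{Gi1} A. Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160 (1998).
\bibitem{Gi2} A. Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).
\bibitem{Gr} T. Graber, \emph{Enumerative geometry of hyperelliptic plane curves}, J. Algebraic Geom. 10 (2001).
\bibitem{Gu} R. Guralnick, \emph{A note on pairs of matrices with rank one commutator}, Linear and Multilinear Algebra 8 (1979).
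\bibitem{KZ} P. Koroteev, A. Zeitlin, \emph{3d mirror symmetry for instanton moduli spaces}, Comm. Math. Phys. 403 (2023).
\bibitem{KS} A. Krug, P. Sosna, \emph{On the derived category of the Hilbert scheme of points on an Enriques surface}, Selecta Math. 21 (2015).
\bibitem{LL} J. Li, W.-P. Li, \emph{Two point extremal Gromov--Witten invariants of Hilbert schemes of points on surfaces}, Math. Ann. 349 (2011).
\bibitem{MOOP} D. Maulik, A. Oblomkov, A. Okounkov, R. Pandharipande, \emph{Gromov--Witten/Donaldson--Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011).
\bibitem{Na} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc. (1999).
\bibitem{Ne} D. Nesterov, \emph{Gromov--Witten/Hurwitz wall-crossing}, arXiv:2208.00889; \emph{Quasimaps to moduli spaces of sheaves}, arXiv:2111.11417.
\bibitem{NS} T. Nevins, J. T. Stafford, \emph{Sklyanin algebras and Hilbert schemes of points}, Adv. Math. 210 (2007).
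\bibitem{OPi} G. Oberdieck, A. Pixton, \emph{Quantum cohomology of the Hilbert scheme of points on an elliptic surface}, arXiv:2312.13188.
\bibitem{Ob} A. Oblomkov, \emph{Double affine Hecke algebras and Calogero--Moser spaces}, Represent. Theory 8 (2004).
\bibitem{OP} A. Okounkov, R. Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).
\bibitem{Si} R. Silversmith, \emph{A mirror theorem for $\operatorname{Sym}^d\PP^r$}, arXiv preprint.
\bibitem{Va} E. Vasserot, \emph{Sur l'anneau de cohomologie du sch\'ema de Hilbert de $\C^2$}, C. R. Acad. Sci. Paris 332 (2001).
\bibitem{Wi} J. Wise, \emph{The genus zero Gromov--Witten invariants of the symmetric square of the plane}, Comm. Anal. Geom. 19 (2011).
\end{thebibliography}
\end{document}
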